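# A short proof that online machine minimization is O(1)-competitive

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jobs with deadlines arrive over time and must be scheduled preemptively on identical machines. Im, Moseley, Pruhs and Stein showed that if $m$ machines suffice offline, then $O(m\log\log m)$ machines suffice online. We give a short, self-contained proof of a stronger statement: $O(m)$ machines suffice online.

## 1. Introduction

An instance is a finite set of jobs. Job $j$ has a release time $r_j$, a deadline $d_j$ and a size $p_j>0$, all revealed at time $r_j$. It must receive $p_j$ units of processing within its *window* $I_j=[r_j,d_j)$. Its *laxity* is $\ell_j=|I_j|-p_j\ge 0$.

Jobs may be preempted and migrated at any time. A machine runs at most one job at a time, and a job runs on at most one machine at a time. An online algorithm is *$c$-competitive*, or *$c$-machine optimal*, if it meets all deadlines on $cm$ machines whenever the instance is feasible on $m$ machines.

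**Previous results.** Phillips, Stein, Torng and Wein [5] proved a lower bound of $5/4$ on the competitive ratio and an upper bound of $O(\log(p_{\max}/p_{\min}))$. Chen, Megow and Schewior [2] obtained $O(\log m)$ in general, and $O(1)$ for laminar and for agreeable instances. Azar and Cohen [1] improved the general bound to $O(\log m/\log\log m)$. The best bound we know of is $O(\log\log m)$, the main theorem of Im, Moseley, Pruhs and Stein [4], who leave open whether a constant ratio is possible.

**Theorem.** *There is a deterministic $O(1)$-competitive algorithm for online machine minimization. It uses at most $4206m$ machines if $m$ is known, and at most four times as many otherwise.*

This implies the main theorem of [4]. We have not tried to optimize the constant.

**What is simpler.** The algorithm of [4] splits the jobs into $\Theta(\log\log m)$ classes and combines three scheduling rules. Its proof imports from [2] the analysis of Earliest Deadline First, the analysis of a budget algorithm, and two lower bounds for "critical pairs". It then sharpens both lower bounds and analyzes Shortest Job First.

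We use two classes of jobs, one of which takes a paragraph. The other needs three short lemmas and a counting argument. The proof of the machine bound relies on no outside result.

**What is new and what is borrowed.** Several ideas come from [2]:

- separating loose jobs from tight jobs;
- scanning jobs from newest to oldest and spending laxity in small equal portions;
- tracing a failure back through waiting times to obtain a load contradiction;
- doubling to estimate $m$.

Lemma 3 is a variant of the lower bound in [2], with a short direct proof. Our treatment of loose jobs adapts a volume argument from [4].

Two ingredients are new. First, in [2] a job has a separate waiting budget for each machine. We use a single cumulative waiting time, which gives information at every scale (Lemma 1). Second, when tracing a failure back, we move to a new set of times only when that set is more than twice as large as the current one (Section 4).

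Throughout, $|S|$ is the total length of a set $S$ of times. All such sets will be finite unions of bounded intervals.

## 2. The algorithm

Until Section 5, the algorithm is given an integer $m$ such that the instance is feasible on $m$ machines.

A job $j$ is *active* at time $t$ if $t\in I_j$ and $j$ is unfinished. It *waits* when it is active but not running. It is *loose* if $\ell_j>|I_j|/2$ and *tight* otherwise. The two classes use separate machines.

### Loose jobs

On $6m$ machines, always run the active loose jobs with the shortest windows, breaking ties in a fixed order.

Suppose a loose job $j$ misses its deadline. Then it waits for more than $|I_j|/2$ time. While it waits, all $6m$ machines run jobs whose windows meet $I_j$ and are no longer than $I_j$. These jobs therefore have total size greater than $3m|I_j|$. But their windows all lie in one interval of length $3|I_j|$, which contradicts feasibility on $m$ machines.

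### Tight jobs

From here through Section 4, "job" means "tight job". Put
$$N=2100m,\qquad M=2N.$$
Order the jobs by release time, breaking ties in a fixed way. "Newer" and "older" refer to this total order. Let $w_j(t)$ be the total time that $j$ has waited before time $t$.

> **Rule.** At time $t$, scan the active jobs from newest to oldest. If $c$ jobs have been selected when the scan reaches $j$, select $j$ if and only if
> $$w_j(t)\ \ge\ \frac{c+1}{M}\,\ell_j .$$
> Run all selected jobs.

For the analysis, we let the rule use as many machines as it asks for. The selection changes only at a release, a completion or a deadline, or when some $w_j$ with $\ell_j>0$ reaches a multiple of $\ell_j/M$. There are finitely many such events, and the selection is constant on the half-open intervals between them.

**Proposition.** *The rule always selects fewer than $M$ jobs.*

Given the Proposition, $c+1\le M$ holds throughout every scan. An active job with $w_j(t)=\ell_j$ is therefore always selected. So no job waits longer than its laxity, and all deadlines are met. Together with the loose jobs, we use at most $M+6m=4206m$ machines.

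Sections 3 and 4 prove the Proposition.

## 3. Three lemmas

Let $a_i(t)$ be the $i$-th newest job running at time $t$, when there is one. The first lemma is the key property of the rule.

**Lemma 1.** *Let $h\ge0$ and $s\ge1$ be integers, and let $j=a_{h+s}(t)$. The times in $[r_j,t)$ at which at least $h$ jobs newer than $j$ run have total length at least $s\ell_j/M$.*

*Proof.* We may assume $\ell_j>0$. By the rule, $w_j(t)\ge(h+s)\ell_j/M$. So before $t$, job $j$ spent at least $s\ell_j/M$ time waiting while $w_j\ge h\ell_j/M$. At each such time, the number $c$ of newer running jobs satisfied
$$(c+1)\ell_j/M>w_j\ge h\ell_j/M,$$
and hence $c\ge h$. ∎

The second lemma is the classical covering argument for intervals.

**Lemma 2.** *Let $A,B$ be sets of times and let $\lambda\ge0$. If every window $I$ in a finite family satisfies $|A\cap I|\le\lambda|B\cap I|$, then the part of $A$ covered by the family has length at most $2\lambda|B|$.*

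*Proof.* Take a minimal subfamily with the same union. Among three intervals with a common point, one lies in the union of the other two. So the subfamily covers no point more than twice. Now sum the assumed inequality over the subfamily. ∎

The third lemma is where offline feasibility enters.

**Lemma 3.** *Let $T$ be a set of times and let $K>0$. Let $H$ be a set of tight jobs with $\ell_j\le K|T\cap I_j|$ for all $j\in H$. Then*
$$\sum_{j\in H}|T\cap I_j|\ \le\ (8K+2)\,m\,|T|.$$

*Proof.* Choose a set $U$ of minimum length subject to
$$|U\cap I_j|\ge2\ell_j\qquad\text{for all }j\in H.$$
The union of the windows satisfies these constraints, because the jobs are tight. The minimum is attained: the window endpoints cut this union into finitely many cells, and only the length of $U$ in each cell matters. We take $U$ to consist of an initial segment of each cell.

Every point of $U$ lies in a window whose constraint holds with equality, since otherwise we could shorten $U$ in that point's cell. Each such window satisfies $|U\cap I_j|=2\ell_j\le2K|T\cap I_j|$. Lemma 2 gives $|U|\le4K|T|$.

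Let $S=T\cup U$. During $S$, a feasible schedule processes each $j\in H$ for at least
$$|S\cap I_j|-\ell_j\ \ge\ \tfrac12|S\cap I_j|\ \ge\ \tfrac12|T\cap I_j|$$
time. On $m$ machines, these amounts sum to at most $m|S|\le(4K+1)m|T|$. ∎

## 4. Proof of the Proposition

Suppose that at least $M=2N$ jobs run at some time. We construct a set of times, each lying in the windows of $N$ distinct jobs, and show that it violates Lemma 3.

### The construction

We maintain a set $T$ of times and a counter $s$. Initially $s=1$, and $T$ is an interval of positive length throughout which at least $2N$ jobs run. For $n=N-1,N-2,\dots,0$, perform the following *step $n$*.

1. For each $t\in T$, take the job $j=a_{2n+s}(t)$ and the times in $[r_j,t)$ at which at least $2n$ jobs newer than $j$ run. Let $F_n$ be the set of all these jobs, and let $W_n$ be the set of all these times. Record $s_n=s$.
2. If $|W_n|>2|T|$, then *jump*: replace $T$ by $W_n$ and reset $s$ to $1$. Otherwise, keep $T$ and increase $s$ by $1$.

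The following invariant shows, in particular, that the jobs $a_{2n+s}(t)$ exist.

> **Invariant.** Before step $n$, every $t\in T$ has a *chain*: distinct jobs $j_i\in F_i$, one for each $i$ with $n<i<N$, whose windows all contain $t$. Moreover, at least $2n+s$ jobs running at $t$ are newer than every job of the chain.

Initially the chains are empty and $2n+s=2N-1$, so the invariant holds. Suppose it holds before step $n$, and let $t\in T$. Then $j_n=a_{2n+s}(t)$ exists and is newer than every job in the chain of $t$. Append it to that chain. There are two cases.

- *No jump.* At time $t$, exactly $2n+s-1=2(n-1)+(s+1)$ running jobs are newer than $j_n$, as required.
- *Jump.* Each $u\in W_n$ arises from some $t\in T$. Give $u$ the extended chain of that $t$. Every job of this chain is released no later than $j_n$ and has its deadline after $t$. Its window therefore contains $[r_{j_n},t)$, and hence $u$. By the definition of $W_n$, at least $2n\ge2(n-1)+1$ jobs newer than $j_n$ run at $u$, as required.

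Let $T^*$ be the final set $T$. Then $|T^*|>0$, and

$$\text{every }t\in T^*\text{ lies in the windows of }N\text{ distinct jobs, one from each }F_n.\tag{1}$$

### At least half of the steps are good

Lemma 1, with $h=2n$, gives
$$\ell_j\le\frac{2N}{s_n}\,|W_n\cap I_j|\qquad\text{for all }j\in F_n.\tag{2}$$

Let $q_n$ be the number of jumps made in steps $n,n-1,\dots,0$. Each jump more than doubles $|T|$, so
$$|W_n|\le2^{1-q_n}|T^*|.\tag{3}$$
Indeed, if step $n$ jumps, then $W_n$ becomes $T$ and $q_n-1$ jumps follow. If it does not jump, then $|W_n|\le2|T|$ and $q_n$ jumps follow.

The $N$ pairs $(q_n,s_n)$ are distinct: from one step to the next, either $q$ decreases, or $q$ stays the same and $s$ increases. The number of integer pairs $q\ge0$, $s\ge1$ with $2^qs\le N/4$ is at most
$$\sum_{q\ge0}\frac{N}{4\cdot2^q}=\frac N2.$$
So at least $N/2$ steps satisfy $2^{q_n}s_n>N/4$. Call these steps *good*.

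### The contradiction

Call a job $j$ *heavy* if $\ell_j\le64|T^*\cap I_j|$, and *light* otherwise. Fix a good step $n$. By (2), every light job $j\in F_n$ satisfies
$$|T^*\cap I_j|<\frac{\ell_j}{64}\le\frac{N}{32s_n}\,|W_n\cap I_j|.$$
By Lemma 2 and (3), the windows of these light jobs cover a part of $T^*$ of length at most
$$\frac{N}{16s_n}\,|W_n|\ \le\ \frac{N}{8\cdot2^{q_n}s_n}\,|T^*|\ <\ \frac{|T^*|}{2}.$$
At every other time of $T^*$, the job from $F_n$ provided by (1) is heavy.

Thus each of at least $N/2$ good steps provides a heavy job on at least half of $T^*$. At any fixed time, different steps provide different jobs, by (1). Therefore
$$\sum_{j\text{ heavy}}|T^*\cap I_j|
=\int_{T^*}\#\{\text{heavy }j:\ t\in I_j\}\,dt
\ \ge\ \frac N2\cdot\frac{|T^*|}{2}
=525\,m\,|T^*|.$$
Lemma 3, with $K=64$, bounds the same sum by $514\,m\,|T^*|$. Since $|T^*|>0$, this is a contradiction. The Proposition follows. ∎

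## 5. When $m$ is unknown

Let $m(t)$ be the minimum number of machines needed offline for the jobs released up to time $t$. The online algorithm can compute it, for example by maximum flow [3].

Send each job released at time $t$ to copy number $k=\lceil\log_2m(t)\rceil$ of the algorithm of Section 2. Copy $k$ has parameter $2^k$ and its own $4206\cdot2^k$ machines, which are opened when it receives its first job.

If copy $k$ receives its last job at time $t$, then all its jobs are feasible on $m(t)\le2^k$ machines. So it meets all their deadlines.

If the whole instance is feasible on $m$ machines, then every copy used has $2^k<2m$. The parameters of the copies used therefore sum to less than $4m$, and fewer than $4\cdot4206\,m$ machines are opened. This proves the Theorem. ∎
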